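\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

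\title[Fourier-extension estimates for arbitrary weights]{Fourier-extension estimates for arbitrary weights: the sharp range of Knapp's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N\ge3$ we characterize the measures $\mu$ on $\R^N$ for which the Fourier extension operator maps $L^2(\Sp)$ into $L^q(\mu)$, provided that
$$q>q_N=2+\frac{\sqrt{N^2+8N-8}-N}{N-1}.$$
The estimate holds if and only if $\mu$ satisfies the tube condition imposed by Knapp's example. The exponent $q_N$ lies below the Stein--Tomas exponent and is optimal in every dimension: for $2\le q<q_N$ the characterization fails, even for bounded weights. As applications we characterize the bounded weights admitting a selfdual Helmholtz resolvent estimate, and we obtain dual bound states of nonlinear Helmholtz equations below the Stein--Tomas exponent without symmetry assumptions.
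\end{abstract}

\maketitle

\section{Introduction}

The theorem of Stein and Tomas \cite{Tomas} asserts that the Fourier extension
$$
\check F_\sigma(x)=(2\pi)^{-\frac N2}\int_{\Sp}e^{i\omega\cdot x}F(\omega)\,d\sigma(\omega)
$$
of a function $F\in L^2(\Sp)$ lies in $L^q(\R^N)$ for $q\ge\frac{2(N+1)}{N-1}$. Knapp's example rules out smaller exponents. Weth and Ye\c{s}il \cite{WY} asked how far this range can be enlarged by weights and symmetries, and they used such improvements to solve nonlinear Helmholtz equations. Their estimates concern an explicit family of weights and $O(N-k)\times O(k)$-invariant functions. The unweighted problem for these functions has since been solved \cite{MO,KLOS}, and optimal results are known for certain power weights in the plane \cite{Mandel}.

Here we consider the general weighted problem. Which Borel measures $\mu\ge0$ satisfy
\begin{equation}\label{ext}
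\int_{\R^N}|\check F_\sigma|^q\,d\mu\le C\,\|F\|_{L^2(\Sp)}^q\qquad\text{for all }F\in L^2(\Sp)\,?
\end{equation}
Knapp's example leads to the following quantity.

\begin{defi}
An $r$-tube is a cylinder of radius $r$ and length $r^2$, with arbitrary position and direction. We put
$$
[\mu]_q:=\sup\bigl\{r^{-\frac{(N-1)q}{2}}\mu(T)\::\:r\ge1,\ T\text{ an $r$-tube}\bigr\},
$$
and $[Q]_q:=[Q\,dx]_q$ for a function $Q\ge0$.
\end{defi}

Our main result determines, up to the endpoint, the exponents for which Knapp's example is the only obstruction to \eqref{ext}.

\begin{theorem}\label{main}
Let $N\ge3$ and $q_N:=2+\frac{\sqrt{N^2+8N-8}-N}{N-1}$.
\begin{itemize}
\item[(i)] If $q_N<q<\infty$, then \eqref{ext} holds if and only if $[\mu]_q<\infty$. The best constant in \eqref{ext} is comparable to $[\mu]_q$, up to factors depending only on $N$ and $q$.
\item[(ii)] If $2\le q<q_N$, there is a nonnegative $Q\in L^\infty(\R^N)$ with $[Q]_q<\infty$ such that \eqref{ext} fails for $\mu=Q\,dx$.
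\end{itemize}
\end{theorem}

We have $q_3=3$, $\frac{2N}{N-1}\le q_N<\frac{2(N+1)}{N-1}$ and $q_N=2+\frac4{N+2}+O(N^{-3})$. For Lebesgue measure, part (i) is the Stein--Tomas theorem with its endpoint. In the terminology of \cite{WY}, it says that for $q>q_N$ the triple $(\{\mathrm{id}\},q,Q)$ is admissible exactly when $[|Q|^q]_q<\infty$. At $q=q_N$ we prove a local estimate with a loss $R^\eps$ (Theorem~\ref{local}). We do not know whether \eqref{ext} holds there.

We turn to the applications. Let $\cR f=\Phi*f$ be the outgoing resolvent of $-\Delta-1$. Kenig, Ruiz and Sogge \cite{KRS} proved that $\cR:L^{p'}\to L^p$ is bounded for $\frac{2(N+1)}{N-1}\le p\le\frac{2N}{N-2}$.

\begin{theorem}\label{resolvent}
Let $N\ge3$, $q_N<p\le\frac{2N}{N-2}$, and let $Q\in L^\infty(\R^N)$ be nonnegative. Then $Q^{1/p}\cR Q^{1/p}$ is bounded from $L^{p'}(\R^N)$ to $L^p(\R^N)$ if and only if $[Q]_p<\infty$.
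\end{theorem}

Combined with the dual variational method of Ev\'equoz and Weth \cite{EW}, this gives the following existence result.

\begin{theorem}\label{nlh}
Let $N\ge3$ and $q_N<p<\frac{2N}{N-2}$. Let $Q\in L^\infty(\R^N)$ be nonnegative with $Q\not\equiv0$, and suppose that $[Q\one_{\{|x|>n\}}]_p\to0$ as $n\to\infty$. Then
$$
-\Delta u-u=Q(x)|u|^{p-2}u
$$
has a nontrivial real solution with $u=(\re\Phi)*(Q|u|^{p-2}u)$, $\int Q|u|^p\,dx<\infty$, and $u\in W^{2,r}(\R^N)$ for $\frac{2(N+1)}{N-1}\le r<\infty$.
\end{theorem}

For instance, the hypothesis on $Q$ holds if $\int_{B_1(x)}Q\to0$ as $|x|\to\infty$ and $[Q]_q<\infty$ for some $q<p$.

Let us compare Theorem~\ref{main} with earlier work on general weights. For $q=2$, the Mizohata--Takeuchi conjecture predicted a sufficient condition in terms of tubes of width one. It was disproved by Cairo \cite{Cairo}, and it fails by a power for the sphere \cite{CFKOZZ}. Carbery, Iliopoulou and Wang \cite{CIW} proved local weighted $L^2$ bounds in terms of the mass of $R^{1/2}$-tubes, and Lemma~\ref{classes} below is a descendant of their argument. A second group of results concerns measures with $\mu(B_r)\lesssim r^a$, see \cite{DGL,DGOWWZ,DZ,Shayya}. The closest one is the local $L^3$ estimate in $\R^3$ for $a=2$ in \cite{DGOWWZ}. Those measures satisfy $[\mu]_3<\infty$, but the tube condition allows a ball of radius $r$ to have mass $r^{5/2}$. We are not aware of an earlier characterization of \eqref{ext} for all measures at any exponent between $2$ and $\frac{2(N+1)}{N-1}$ in dimensions $N\ge3$.

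The proof of (i) studies a hypothetical worst counterexample to the local estimate. Guth's polynomial partitioning and transverse equidistribution \cite{G1,G2,GHI} force it to be tangent to a two-dimensional variety. There we combine the Furstenberg set theorem of Ren and Wang \cite{RW} with refined decoupling \cite{GIOW,DORZ}. This combination was introduced by Wang and Wu \cite{WW}; see \cite{CGLW} for weighted estimates in the plane. Two further ideas are needed to reach $q_N$. First, for $N\ge4$ partitioning alone loses a power on three-dimensional varieties. We compensate by proving a stronger inequality near varieties of dimension two and three, which gains when the longest tubes are light. Second, the Furstenberg estimate applies only after removing a set of directions depending on the point. We remove them by smooth multipliers which are compatible with decoupling. Part (ii) uses the lattice example of \cite{BBCRV}, in the lower dimensional form of \cite{DKWZ,DORZ}.

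Section~\ref{s2} sets up the induction, and Section~\ref{s3} contains the estimates for passing to a smaller scale. The local estimate is proved in Section~\ref{s4}, Theorem~\ref{main} in Section~\ref{s5}, and the applications in Section~\ref{s6}.

Finally, some notation. We put $d=N-1$ and write points of $\R^N$ as $X=(x,t)\in\R^d\times\R$. The $r$-neighbourhood of a set $Z$ is $N_r(Z)$, and $\|\mu\|$ is the total mass of $\mu$. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$.

\section{Wave packets and tangent configurations}\label{s2}

A \emph{phase} is a smooth function $\phi$ on $[-2,2]^d$ with $\phi(0)=0$, $\nabla\phi(0)=0$ and $\frac12\le D^2\phi\le2$, whose higher derivatives obey fixed bounds. We choose these bounds so that $\eps^{-2}(1-\sqrt{1-\eps^2|\xi|^2})$ is a phase for small $\eps$. Let
$$
Ef(x,t)=\int e^{i(x\cdot\xi-t\phi(\xi))}f(\xi)\,d\xi .
$$
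A \emph{box} of radius $r\ge1$ is a set $\{|x-x_0-(t-t_0)v|\le r,\ |t-t_0|\le r^2\}$ with slope $|v|\le10d$. Let $\langle\mu\rangle_q$ be the supremum over all boxes of $r^{-dq/2}$ times the mass of the box. Clearly $\langle\mu\rangle_q\lesssim[\mu]_q$.

For $\xi_0\in[-\frac32,\frac32]^d$ and $0<\ell\le\frac14$, put
$$
A(x,t)=\bigl(\ell(x-t\nabla\phi(\xi_0)),\ell^2t\bigr),\qquad \tilde f(\xi)=\ell^{d/2}f(\xi_0+\ell\xi),\qquad\tilde\mu=\ell^{dq/2}A_*\mu .
$$
If $\tilde E$ belongs to the phase $\ell^{-2}(\phi(\xi_0+\ell\xi)-\phi(\xi_0)-\ell\nabla\phi(\xi_0)\cdot\xi)$, then
\begin{equation}\label{rescale}
|Ef|=\ell^{d/2}|\tilde E\tilde f|\circ A,\qquad\|\tilde f\|_2=\|f\|_2,\qquad\langle\tilde\mu\rangle_q\le\langle\mu\rangle_q .
\end{equation}

Until the end of Section~\ref{s4} we take $q=q_N$ and put
$$
\gamma=1-\frac2q,\qquad\alpha=\frac{d(q-2)}4,\qquad\vt=\frac13-\gamma .
$$
The definition of $q_N$ means that $2\alpha^2+(d+1)\alpha=d$. Consequently
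\begin{equation}\label{ids}
\alpha=1-\frac{3\gamma}2,\qquad\frac{d\gamma}2=\alpha(1-\gamma),\qquad\frac{dq}4=\frac d2+\alpha,\qquad0<\gamma\le\frac13 .
\end{equation}

\begin{theorem}\label{local}
If $\mu$ is supported in $[-R,R]^N$, $R\ge1$, and $f$ is supported in $[-1,1]^d$, then for every $\eps>0$, uniformly in the phase,
$$
\int|Ef|^2\,d\mu\le C_\eps R^\eps\langle\mu\rangle_{q_N}^{1-\gamma}\|\mu\|^\gamma\|f\|_2^2 .
$$
\end{theorem}

We first list the results from the literature used in its proof. An \emph{$m$-variety} in $\R^n$ is the common zero set of $n-m$ polynomials whose gradients are linearly independent on that set. Its degree is the largest of their degrees. We regard $\R^n$ as an $n$-variety of degree one.

\begin{itemize}
\item[(P)] For a finite absolutely continuous measure on $\R^m$ and $D\ge1$, there is a polynomial $P\not\equiv0$ of degree at most $D$ such that each component of $\{P\neq0\}$ carries a fraction $\lesssim D^{-m}$ of the mass \cite{G1}.
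\item[(W)] An $m$-variety $Z\subset\R^n$ of degree $D$ satisfies $|N_r(Z)\cap B_s|\lesssim D^nr^{n-m}s^m$ for every ball $B_s$ of radius $s\ge r$ \cite{Wongkew}.
\item[(G)] Given a cylinder of radius $r$, the points of $Z$ in it at which $\Tan_zZ$ makes an angle larger than $a$ with the axis are covered by $\lesssim D^n$ balls of radius $\lesssim r/a$ \cite[Lemma 5.7]{G2}.
\item[(D)] Let $2\le m\le N$ and $p=\frac{2(m+1)}{m-1}$. Let $\tau$ run over disjoint cubes of side $H^{-1}$, and let $F_\tau$ have Fourier support within $O(H^{-2})$ of the graph of $-\phi$ over a bounded dilate of $\tau$. If the normals over all these cubes make an angle $O(H^{-1})$ with one $m$-dimensional subspace, then $\|\sum F_\tau\|_p\lesssim_\eps H^\eps(\sum\|F_\tau\|_p^2)^{1/2}$. This is the theorem of \cite{BD} applied in that subspace; see \cite[Lemma 9.3]{G2} and \cite[Section 2]{DORZ}.
\item[(F)] Call a family of dyadic $\delta$-squares a $(\delta,s,C)$-set if each ball of radius $r\ge\delta$ meets at most a fraction $Cr^s$ of it. For dyadic $\delta$-tubes use the same definition in the space of lines. Given $s\in(0,1]$, $\beta\in(0,2]$ and $\eps>0$, there is $\eps'>0$ such that the following holds for small $\delta$. If each square of a $(\delta,\beta,\delta^{-\eps'})$-set in $[0,1]^2$ is met by a $(\delta,s,\delta^{-\eps'})$-set of $\sim M$ tubes, then the total number of tubes is $\gtrsim M\delta^{\eps-\min\{\beta,(s+\beta)/2,1\}}$ \cite[Theorem 4.1]{RW}.
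\end{itemize}

\subsection*{Conventions}
Until the end of Section~\ref{s4}, all objects belong to sequences along which $R\to\infty$, $R\in4^\N$, and we pass to subsequences freely. We write $A\la B$ for $A\le R^{o(1)}B$. An inequality valid for all sequences holds uniformly over any family of them, as one sees by selecting the worst member for each $R$. Errors of relative size $O(R^{-k})$ for every $k$ are called \emph{negligible} and are omitted. We fix a nondecreasing function $h_0(R)\ge\log^3R$ with $h_0(R)=R^{o(1)}$, so large that the Schwartz tails occurring below are negligible beyond $h_0(R)$ times their natural scale.

\subsection*{Wave packets}
Choose a real $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{k\in\Z^d}\psi(\cdot-k)^2=(2\pi)^{-d}$. The functions
$$
g_T(\xi)=R^{d/4}\psi(R^{1/2}(\xi-\theta_T))e^{-iy_T\cdot\xi},\qquad T=(\theta_T,y_T)\in R^{-1/2}\Z^d\times R^{1/2}\Z^d,
$$
form a Parseval frame. Put $u_T=Eg_T$, $v_T=(\nabla\phi(\theta_T),1)$ and $\dist_T(X)=|x-y_T-t\nabla\phi(\theta_T)|$. Integration by parts gives
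$$
|u_T|\lesssim_kR^{-d/4}(1+R^{-1/2}\dist_T)^{-k}\qquad\text{for }|t|\le2R .
$$
Given $h$ with $h_0(R)\le h\la1$, we identify $T$ with the tube $\{\dist_T\le h^2R^{1/2},\ |t|\le2R\}$.

\begin{defi}\label{config}
A configuration at scale $R$ consists of a phase, a number $h$ as above, a sum $u=\sum_{T\in\T}a_Tu_T$ over tubes which meet $[-R,R]^N$ and have $|\theta_T|_\infty\le1+o(1)$, and a measure $\mu$ on $[-R,R]^N\cap\bigcup_{\T}T$ with $\langle\mu\rangle_q\le1$. We put
$$
\cE=\sum_{T\in\T}|a_T|^2,\qquad\nu=R^{-dq/4}\max_{T\in\T}\mu(T)\la1 .
$$
The configuration is $m$-tangent if there are an $m$-variety $Z$ of degree $\la1$ and numbers $h^2R^{1/2}\le w\le W\la R^{1/2}$ with $W/(w\log^2R)\to\infty$, such that $\supp\mu\subset N_w(Z)$ and
\begin{equation}\label{tangent}
\angle(v_T,\Tan_zZ)\la R^{-1/2}\qquad\text{if }T\in\T,\ z\in Z\cap\{|t|\le2R\},\ \dist_T(z)\le W .
\end{equation}
\end{defi}

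Every configuration is $N$-tangent. Tangency is preserved when we decrease $\mu$ or discard tubes. In the latter case we tacitly restrict $\mu$ to the remaining tubes.

Put $\vt_2=\vt_3=\vt$, and $\vt_m=0$ for $m\ge4$. For $2\le m\le N$, let $\eta_m$ be the least nonnegative number such that all $m$-tangent configurations satisfy
\begin{equation}\label{hyp}
\int|u|^2\,d\mu\la\cB:=R^{\eta_m}\nu^{\vt_m}\|\mu\|^\gamma\cE .
\end{equation}
Since $\|\mu\|\le R^C\nu$, the number $\eta_m$ is finite, and negligible errors in $u$ are harmless in \eqref{hyp}. Theorem~\ref{local} follows once we show that $\eta_N=0$.

If $\eta_m>0$, a diagonal argument gives an \emph{extremal} configuration, that is, one with $\int|u|^2d\mu\ga\cB>0$. If its measure is split into $\la1$ pieces, one of them is again extremal. Moreover, \eqref{hyp} gives
\begin{equation}\label{small}
\int|u|^2\,d\mu'\la(\|\mu'\|/\|\mu\|)^\gamma\,\cB\qquad\text{for }0\le\mu'\le\mu .
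\end{equation}
Unless stated otherwise, we normalize $\cE=1$.

\subsection*{Change of scale}
Let $K\in4^\N$ with $K\to\infty$ and $K\le R^\zeta$ for a fixed $\zeta<\frac12$, and put $\rho=R/K$. Partition $[-R,R]^N$ into cubes $B$ of side $2\rho$ with centres $c_B$. After translating $c_B$ to the origin, we can expand $u$ in the frame at scale $\rho$, keeping the same $h$. We write this expansion as $\sum a_Su_S$, and denote by $B(S)$ the cube to which the small tube $S$ belongs.

Call $T$ a \emph{parent} of $S$ if $|\theta_T-\theta_S|\lesssim\rho^{-1/2}$ and $\dist_T\le hR^{1/2}$ at the centre of $S$. A parent contains $S$. Only parents contribute non-negligibly to $a_S$, and we discard tubes $S$ without one. By the frame property, a family $\cS$ of tubes belonging to one cube satisfies
\begin{equation}\label{bessel}
\sum_{S\in\cS}|a_S|^2\le\sum\bigl\{|a_T|^2:T\text{ is a parent of some }S\in\cS\bigr\}.
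\end{equation}

\section{Decoupling and localization}\label{s3}

Fix an $m$-tangent configuration. Let $J\to\infty$ slowly, and choose $H\in2^\N$ with $H^J\le R^{1/2}\le(2H)^J$, so that $H\la1$. If $J$ grows slowly enough, then constants depending on $J$ are $\la1$, while $h$ and the implicit factor in \eqref{tangent} are $H^{o(1)}$. Implicit constants may now depend on $J$.

A \emph{cap} of level $j\in\{1,\dots,J\}$ is a dyadic cube $\tau=\xi_\tau+[0,\ell)^d$ of side $\ell=\ell_\tau=H^{-j}$ which contains some $\theta_T$. Its children are the caps of level $j+1$ inside it. Define the norm
$$
d_\tau(x,t)=\ell|x-t\nabla\phi(\xi_\tau)|+\ell^2|t| .
$$
For $\tau'\subset\tau$ we have $d_{\tau'}/\ell_{\tau'}\lesssim d_\tau/\ell_\tau$.

Let $R^{1/2}\le\rho\le R$. A positive function $F$ is \emph{$\tau$-slow} at scale $\rho$ if
$$
F(X+Y)\le C\exp\bigl(C(d_\tau(Y)/\ell\rho)^{1/2}\bigr)F(X)\qquad\text{for all }X,Y .
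$$
This property passes to sums, products and quotients, and from a cap to the caps containing it. If $\theta_T\in\tau$, it holds for
$$
\Omega_T^\rho=\exp\bigl(-(\dist_T/h\rho)^{1/2}\bigr).
$$

\begin{defi}
A filter at scale $\rho$ assigns to every cap $\tau$ a $\tau$-slow function $0<\chi_\tau\le1$ whose Fourier support lies in the polar body of $\{d_\tau\le\ell_\tau\rho\}$. We put
$$
\chi_{T,\tau}=\prod_{\theta_T\in\tau'\subset\tau}\chi_{\tau'},\qquad\chi_T=\prod_{\theta_T\in\tau'}\chi_{\tau'},\qquad u^B=\sum_Ta_T\chi_T(c_B)u_T .
$$
\end{defi}

The trivial filter $\chi_\tau\equiv1$ is allowed. For any filter, let
$$
U_\tau(X)=\sup_{|X'-X|\le C\rho}\Bigl|\sum_{\theta_T\in\tau}a_T\chi_{T,\tau}(X')u_T(X)\Bigr|,\qquad G_\tau=R^{-d/2}\sum_{\theta_T\in\tau}|a_T|^2\chi_{T,\tau}\,\Omega_T^{\sqrt R}.
$$
The next lemma is a filtered form of refined decoupling. Pruning at every angular scale is also used in \cite{GMW}.

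\begin{lemma}\label{dec}
Let $p=\frac{2(m+1)}{m-1}$ and fix a level $j\le J-3$. For each cap $\tau$ of this level, let $\mu_\tau$ be a measure which is supported within $d_\tau$-distance $H$ of $\supp\mu$ and gives mass $\la1$ to unit $d_\tau$-balls. Then
$$
\sum_\tau\int U_\tau^2\,d\mu_\tau\la(\ell^{d+2}R)^{\frac2p}\Bigl(\sum_\tau\int G_\tau\,d\mu_\tau\Bigr)^{1-\frac2p}.
$$
\end{lemma}

\begin{proof}
Add $R^{-k}\ell_\tau^d$ to each $G_\tau$, with $k$ arbitrarily large, so that negligible errors may be divided by $G_\tau$. Put $F_\tau=\sum_{\theta_T\in\tau}a_T\chi_{T,\tau}u_T$. Summing over the children of $\tau$, we have $F_\tau=\chi_\tau\sum F_{\tau'}$ and $G_\tau\ge\chi_\tau\sum G_{\tau'}$. Let $Y_\tau$ be the $H^3$-neighbourhood of $\supp\mu$ with respect to $d_\tau$, and let
$$
I_i=\sum_{\tau\text{ of level }i}\int_{Y_\tau}|F_\tau|^pG_\tau^{1-p/2}\,dX .
$$
We claim that $I_i\lesssim H^{1/J}I_{i+1}$ for $i\le J-4$.

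Cover $Y_\tau$ by boundedly overlapping $d_\tau$-balls $\Delta$ of radius $H^2$, and let $\Delta^*$ be the concentric balls of radius $H^3$. For each child $\tau'$, the ball $\Delta^*$ lies in $Y_{\tau'}$, and $G_{\tau'}$ is comparable to a constant on it because $\ell_\tau R^{1/2}\ge H^4$. All tubes with $\theta_T\in\tau$ which meet $\Delta^*$ pass within $O(w)$ of one point of $\supp\mu$. By \eqref{tangent}, after the rescaling \eqref{rescale} their directions lie within $H^{-1}$ of an $m$-dimensional subspace. The filter enlarges the Fourier support of $F_{\tau'}$ only by a bounded multiple of the polar body of $\{d_{\tau'}\le1\}$, which (D) permits.

Let $\varphi_\Delta$ be a band-limited Schwartz cutoff adapted to $\Delta$. Apply (D) to the non-negligible functions $\varphi_\Delta F_{\tau'}$, and then H\"older's inequality:
$$
\int_\Delta\Bigl|\sum_{\tau'}F_{\tau'}\Bigr|^p\Bigl(\sum_{\tau'}G_{\tau'}\Bigr)^{1-p/2}\lesssim H^{1/J}\sum_{\tau'}\int_{\Delta^*}|\varphi_\Delta F_{\tau'}|^pG_{\tau'}^{1-p/2}.
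$$
Since $\chi_\tau^{1+p/2}\le1$ and $\sum_\Delta|\varphi_\Delta|^p\lesssim1$, the claim follows.

At level $J-3$, only $\la1$ tubes of a given cap contain a given point. Hence $|F_\tau|^2\la G_\tau$ on $Y_\tau$, and $I_{J-3}\la\sum_\tau\int_{Y_\tau}G_\tau\la R$. Thus $I_j\la R$. Because of its Fourier support, $|F_\tau|^p$ is bounded by its weighted averages over unit $d_\tau$-balls, and these have volume $\sim\ell^{-d-2}$. Therefore
$$
\sum_\tau\int|F_\tau|^pG_\tau^{1-p/2}\,d\mu_\tau\la\ell^{d+2}R,
$$
and H\"older's inequality proves the lemma with $|F_\tau|$ in place of $U_\tau$.

Finally, all $\chi_{T,\tau}$ have Fourier support in a ball of radius $O(1/\rho)$. Reproducing them with a Gevrey cutoff equal to one on that ball, we get
$$
U_\tau(X)\lesssim\rho^{-N}\int e^{-|Y/\rho|^{2/3}}|F_\tau^Y(X)|\,dY,
$$
where $F_\tau^Y$ is formed with the translated filter $\chi(\cdot+Y)$. This translation multiplies $G_\tau$ by at most $C\exp(C|Y/\rho|^{1/2})$. Minkowski's inequality completes the proof.
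\end{proof}

For the rest of this section, let $K=R^{\zeta+o(1)}$ with a fixed $\zeta\in(0,\frac12)$, and fix a filter at scale $\rho=R/K$. Let $a_S$ denote the coefficients of $u^{B(S)}$. For $D\in2^\Z$ with $D\le K$, put
$$
\nu_D=\nu\,K^{\alpha+\frac{m-1}2}D^{-\frac{m+1}2}.
$$
We place each $S$ with $\mu(S\cap B(S))>0$ in the class $\cS_D$, where $D\le K$ is maximal with $\mu(S\cap B(S))\le\nu_D\rho^{dq/4}$. There are $O(\log R)$ classes. Let $u_D$ be the function which equals $\sum_{S\in\cS_D,\,B(S)=B}a_Su_S$ on $B$. Then $u^B=\sum_Du_D$ holds $\mu$-a.e.\ on $B$, up to a negligible error.

\begin{lemma}\label{classes}
We have $\sum_{S\in\cS_D}|a_S|^2\la D$.
\end{lemma}

\begin{proof}
For $D=K$ this follows from \eqref{bessel}, since each $T$ meets $O(K)$ cubes. Let $D<K$, so that $\mu(S\cap B(S))\sim\nu_D\rho^{dq/4}$ for $S\in\cS_D$. Choose the level with $\ell\le\rho^{-1/2}<H\ell$. Plancherel's theorem on the time slice through $c_{B(S)}$ gives points $X_{S,\tau}\in S$ in that slice with
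$$
|a_S|^2\la\rho^{d/2}\sum_\tau U_\tau(X_{S,\tau})^2,
$$
where $\tau$ runs over the $\la1$ caps within $O(\rho^{-1/2})$ of $\theta_S$. The measures $\mu_\tau=\sum_{S\in\cS_D}\delta_{X_{S,\tau}}$ satisfy the hypotheses of Lemma~\ref{dec}.

If $\theta_T\in\tau$ and $\Omega_T^{\sqrt R}(X_{S,\tau})$ is not negligible, then $S\subset T$. For fixed $\tau$ the sets $S\cap B(S)$ have overlap $\la1$. So for fixed $T$ this happens for $\la K^{dq/4}\nu/\nu_D$ tubes $S$, and by \eqref{ids}
$$
\sum_\tau\int G_\tau\,d\mu_\tau\la\rho^{-d/2}K^{-\frac{m-1}2}D^{\frac{m+1}2}.
$$
Since $\ell^{d+2}R\le\rho^{-d/2}K$ and $\frac2p=\frac{m-1}{m+1}$, Lemma~\ref{dec} gives the assertion.
\end{proof}

Put $\kappa_m=\vt_m(\alpha+\frac{m-1}2)-\frac\gamma2(N-m)$. From \eqref{ids} one computes
\begin{equation}\label{kappa}
\kappa_2=\gamma-\tfrac12,\qquad\kappa_3=-\vt,\qquad\kappa_m+1-\gamma m=\tfrac\gamma2(4-m-3\gamma)<0\quad\text{for }m\ge4 .
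\end{equation}

\begin{proposition}\label{loc}
Let $\mu=\sum_i\mu_i$, where each $\mu_i$ is carried by one cube $B_i$. Let $\cE_i$ be the sum of $|a_T\chi_T(c_{B_i})|^2$ over all $T$ with $\mu_i(T)>0$. Let $n(S)$ be the number of $i$ with $B_i=B(S)$ and $\mu_i(S)>0$. Then
$$
\int|u_D|^2\,d\mu\la\cB\,K^{\kappa_m-\eta_m}D^{-\vt_m\frac{m+1}2}\Bigl(\sum_i\frac{\|\mu_i\|}{\|\mu\|}\cE_i\Bigr)^\gamma\Bigl(\sum_{S\in\cS_D}n(S)|a_S|^2\Bigr)^{1-\gamma}.
$$
\end{proposition}

\begin{proof}
Fix $i$, let $\cS=\{S\in\cS_D:B(S)=B_i,\ \mu_i(S)>0\}$, and discard the tubes with $\mu_i(T)=0$. By H\"older's inequality in $i$, it suffices to prove
\begin{equation}\label{piece}
\int|u_D|^2\,d\mu_i\la\rho^{\eta_m}\nu_D^{\vt_m}\bigl(K^{-\frac{N-m}2}\|\mu_i\|\cE_i\bigr)^\gamma\Bigl(\sum_{S\in\cS}|a_S|^2\Bigr)^{1-\gamma}.
\end{equation}
For $m=N$ this follows from \eqref{hyp} and \eqref{bessel}. For $m<N$ we use translates of $Z$, following \cite{G2,GHI}.

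\emph{Step 1: Layers.} Let $w'=h^2\rho^{1/2}$. For $b\in\R^N$ with $|b|\le w\log^2R$, let $\mu^b$ be the restriction of $\mu_i$ to $N_{w'}(Z+b)$, and let $\cS^b=\{S\in\cS:\mu^b(S)>0\}$. Applying \eqref{tangent} to parents, we see that $\cS^b$ and $\mu^b$ form a configuration at scale $\rho$ which is $m$-tangent to $Z+b$, with widths $w'$ and $w'\log^3R$. Hence
\begin{equation}\label{layer}
\int|u_D|^2\,d\mu^b\la\rho^{\eta_m}\nu_D^{\vt_m}\|\mu^b\|^\gamma\cE^b,\qquad\cE^b:=\sum_{S\in\cS^b}|a_S|^2 .
\end{equation}
Moreover, every $S\in\cS^b$ lies in $N_{w''}(Z+b)$ for some $w''\la\rho^{1/2}$. To see this, take a parent $T$, start at a point of $Z+b$ within $w'$ of $S$, and follow the tangential projection of $v_T$ for time $O(\rho)$. By \eqref{tangent}, this curve stays within distance $\la\rho R^{-1/2}$ of a line with direction $v_T$. In particular, it stays in the region where \eqref{tangent} applies. Since $|v_S-v_T|\lesssim\rho^{-1/2}$, the inclusion follows.

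\emph{Step 2: We claim that}
\begin{equation}\label{equi}
\cE^b\la K^{-\frac{N-m}2}\cE_i .
\end{equation}
For $\theta\in\rho^{-1/2}\Z^d$, let $F_\theta$ be obtained from $u^{B_i}$ by multiplying each $g_T$ by $\psi(\rho^{1/2}(\xi-\theta))$. The summands are still wave packets adapted to the tubes $T$. Let $L$ be the slab of times covered by $B_i$. Bessel's inequality on each time slice and Step 1 give
$$
\cE^b\lesssim\rho^{-1}\sum_\theta\int_{L\cap N_{w''}(Z+b)}|F_\theta|^2 .
$$
Cover $L$ by boundedly overlapping balls $\Delta$ of radius $R^{1/2}$. On $\Delta$ we replace $F_\theta$ by its partial sum $F$ over the set $\T'$ of tubes which meet $\Delta$ and have $|\theta_T-\theta|\lesssim\rho^{-1/2}$. Each tube occurs for $\la\rho R^{-1/2}$ pairs $(\theta,\Delta)$. So \eqref{equi} follows from
\begin{equation}\label{equi2}
\int_{\Delta\cap N_{w''}(Z+b)}|F|^2\la K^{-\frac{N-m}2}R^{1/2}\sum_{T\in\T'}|a_T\chi_T(c_{B_i})|^2 .
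\end{equation}

For each $z\in Z$ with $z+b\in2\Delta$, the points $\nabla\phi(\theta_T)$, $T\in\T'$, lie within some $\eps_0\la R^{-1/2}$ of the $(m-1)$-plane $A_z=\{v:(v,1)\in\Tan_zZ\}$. We may assume that such a $z$ exists. Fix a large constant $C_0$. Let $k\le m-1$ be minimal such that these points lie within $C_0^{m-k}\eps_0$ of a $k$-plane, and let $V$ be the direction space of that plane. Every unit vector of $V$ is within $O(1/C_0)$ of the direction space of every $A_z$. Otherwise a normal vector of $A_z$ would confine the points to the $C_0^{m-k+1}\eps_0$-neighbourhood of a $(k-1)$-plane.

Let $V'=(D^2\phi(\theta)^{-1}V)^\perp\subset\R^d\times\{0\}$. Since $D^2\phi$ is positive definite, $V$ and $V'$ are uniformly complementary in $\R^d$. Hence $V'+\Tan_zZ=\R^N$, with uniform transversality, for all $z$ as above. Lifting segments under the projection of $Z+b$ along $V'$, we obtain for each translate $\Pi$ of $V'$
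$$
\Pi\cap\Delta\cap N_{w''}(Z+b)\subset N_{Cw''}\bigl(\Pi\cap(Z+b)\bigr).
$$
By Sard's theorem, $\Pi\cap(Z+b)$ is a variety of codimension $N-m$ in $\Pi$ for almost every $\Pi$. By (W), the left side then has measure $\la K^{-(N-m)/2}R^{(\dim V')/2}$.

On the other hand, Taylor's formula and $\rho^{-1}\le R^{-1/2}$ show that the $\theta_T$ lie within distance $\la R^{-1/2}$ of a translate of $D^2\phi(\theta)^{-1}V$. So $F|_\Pi$ has Fourier support in a ball of radius $\la R^{-1/2}$, and Bernstein's inequality gives $\sup_\Pi|F|^2\la R^{-(\dim V')/2}\int_\Pi|F|^2$. The planes $\Pi$ which meet $\Delta$ lie in a time slab of thickness $2R^{1/2}$. Integrating over them and using Plancherel's theorem, we get \eqref{equi2}.

\emph{Step 3: Averaging.} Let $P_r(X)$ be the integral of $e^{-|b|/w}$ over all $b$ with $X\in N_r(Z+b)$. Considering a maximal $w'$-separated subset of $Z$, we see that $P_{w''}\la P_{w'}$. On $\supp\mu$ we have $(w')^N\lesssim P_{w'}\lesssim w^N$, and the range $|b|>w\log^2R$ contributes negligibly. After splitting $\mu_i$ into $O(\log R)$ parts, we may assume that $P_{w'}\sim P_0$ holds $\mu_i$-a.e.\ for a constant $P_0$. The measure $d\lambda=P_0^{-1}e^{-|b|/w}db$ on $\{|b|\le w\log^2R\}$ then satisfies
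$$
\int\mu^b\,d\lambda\sim\mu_i,\qquad\int\cE^b\,d\lambda\la\sum_{S\in\cS}|a_S|^2 .
$$
Integrate \eqref{layer} with respect to $\lambda$, bound $(\cE^b)^\gamma$ by \eqref{equi}, and apply H\"older's inequality. This gives \eqref{piece}.
\end{proof}

\section{The local extension estimate}\label{s4}

We first lower the dimension of the variety.

\begin{proposition}\label{descent}
If $3\le m\le N$ and $\eta_m>0$, then $\eta_{m-1}\ge\eta_m$.
\end{proposition}

\begin{proof}
Take an extremal $m$-tangent configuration and the trivial filter. Fix $\zeta\in(0,\frac12)$ and $K\sim R^\zeta$. We shall use that $\kappa_m\le0$, that $\vt_m\frac{m+1}2\le1-\gamma$, and that
\begin{equation}\label{cellular}
K^{\kappa_m}D^{1-\gamma m-\vt_m\frac{m+1}2}\le1\qquad\text{for }1\le D\le K .
\end{equation}
For $m=3$ the left side of \eqref{cellular} equals $(D/K)^\vt$. For $m\ge4$ it suffices to check $D=1$ and $D=K$, using \eqref{kappa}.

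\emph{Step 1: The cells.} For $X\in\supp\mu$ choose $z(X)\in Z$ within distance $w$. Passing to one of $O(1)$ pieces of $\mu$, we find a coordinate projection $\pi:\R^N\to\R^m$ such that the Jacobian $\mathcal J$ of $\pi|_Z$ is at least $c=c(N)>0$ at all the points $z(X)$. For dyadic $D\in[1,K]$, apply (P) to a unit scale mollification of $\pi_*\mu$ to obtain a polynomial $P_D$. Let $P=\prod_DP_D$. Write $\mu=\mu^{\rm wall}+\mu^{\rm cell}$, where $\mu^{\rm wall}$ is the restriction to the points with $\dist(\pi X,\{P=0\})\le2w$. We claim that
\begin{equation}\label{cellgain}
\int|u|^2\,d\mu^{\rm cell}\la K^{-\eta_m}\cB .
\end{equation}

Form the classes $\cS_D$ for $\mu^{\rm cell}$. For $D<1$, the bound for $u_D$ follows from Lemma~\ref{classes} and Proposition~\ref{loc}, with the cubes as pieces. For $D\ge1$, take as pieces the sets $B\cap\pi^{-1}(O)$, where $O$ is a component of $\{P_D\ne0\}$. Each cell $\pi^{-1}(O)$ has $\mu^{\rm cell}$-mass $\lesssim D^{-m}\|\mu\|$. If $T$ has positive mass in a cell, then its axis enters that cell, and this happens for at most $D+1$ cells. Therefore
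$$
\sum_i\|\mu_i\|\cE_i\lesssim D^{1-m}\|\mu\| .
$$
If $n(S)\ge n\ge2$, then the axis of each parent of $S$ crosses $\{P_D\circ\pi=0\}$ at least $n-1$ times during the time interval of $B(S)$. For a given $T$ this occurs for $O(D/n)$ cubes. Using \eqref{bessel} for dyadic $n\ge2$ and Lemma~\ref{classes} for $n=1$, we get $\sum_{\cS_D}n(S)|a_S|^2\la D$. Proposition~\ref{loc} and \eqref{cellular} now prove \eqref{cellgain}. Hence $\mu^{\rm wall}$ is extremal.

\emph{Step 2: The wall.} The set $\{\mathcal J=c/2\}$ is cut out of $Z$ by a polynomial $P'$ of degree $\la1$. Put $P''=(P\circ\pi)P'$. For $X\in\supp\mu^{\rm wall}$, lift to $Z$ a shortest segment from $\pi z(X)$ to $\{P=0\}$, stopping if $\mathcal J$ reaches $c/2$. This path has length $O(w)$ and ends at a zero of $P''$. Also, $P''$ does not vanish identically on $Z$ near $z(X)$. By compactness, for a small regular value $\eps>0$ of $(P'')^2|_Z$, the $(m-1)$-variety $Z'=Z\cap\{(P'')^2=\eps\}$ passes within $O(w)$ of all these points $X$. Its degree is $\la K$.

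Since $\zeta$ was arbitrary, a diagonal argument yields an extremal $m$-tangent configuration with $\supp\mu\subset N_{w_1}(Z')$, where $w_1=Cw$ and $Z'$ is an $(m-1)$-variety of degree $\la1$.

\emph{Step 3: Transverse tubes.} For this configuration, fix again $\zeta$ and $K\sim R^\zeta$, and put $W_1=w_1\log^3R$. Let $\T_B$ consist of the tubes meeting $B$ for which some $z\in Z'$, with time coordinate within $2\rho$ of that of $c_B$, satisfies
$$
\dist_T(z)\le2W_1\qquad\text{and}\qquad\angle(v_T,\Tan_zZ')>W_1/\rho .
$$
By (G), each $T$ lies in $\la1$ of the families $\T_B$. Apply Proposition~\ref{loc}, with a single piece, to the $m$-tangent configuration formed by $\T_B$ and $\mu|_B$. After normalization, the last sum there is $\la\min\{1,D\}$. Thus
$$
\int_B\Bigl|\sum_{T\in\T_B}a_Tu_T\Bigr|^2d\mu\la K^{-\eta_m}\cB\sum_{T\in\T_B}|a_T|^2,
$$
and the sum over $B$ is $\la K^{-\eta_m}\cB$.

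Consequently, on some cube $B$ the remaining tubes contribute $\ga K^{-N}\cB$. Expand their sum at scale $\rho$. The small tubes satisfy the angle condition for $Z'$, with widths $w_1,W_1$ and angle $\la K\rho^{-1/2}$. Let $\zeta\to0$ by another diagonal argument. Then $K\la1$, and we obtain an $(m-1)$-tangent configuration whose integral is $\ga\cB$ and whose parameters $\nu,\|\mu\|,\cE$ are $\la$ the original ones. Since $\nu\la1$ and $\vt_{m-1}\ge\vt_m$, it follows that $\eta_{m-1}\ge\eta_m$.
\end{proof}

It remains to treat $m=2$. We use (F) in the following weighted form.

\begin{lemma}\label{furst}
Let $0<s<1$, $0<\beta<2$, $\omega\le\min\{\beta,\frac{s+\beta}2,1\}$ and $\eps>0$. There is $\eps'>0$ with the following property for small $\delta$. Let $\mu$ be a probability measure on $[-1,1]^N$ with $\mu(B_r(X))\le\delta^{-\eps'}r^\beta$ for all $X$ and $r\ge\delta$. Let $\lambda$ be a probability measure on a finite set of lines, and let $\Lambda>0$. Suppose that for $\mu$-a.e.\ $X$ there is a measure $\lambda_X\le\lambda$, carried by lines meeting $B_\delta(X)$, such that $\|\lambda_X\|\ge\delta^{\eps'}\Lambda$, and such that the lines with directions in any ball of radius $r\ge\delta$ have $\lambda_X$-mass at most $\delta^{-\eps'}\Lambda r^s$. Then $\Lambda\le\delta^{\omega-\eps}$.
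\end{lemma}

\begin{proof}
First let $N=2$. Group the points into dyadic $\delta$-squares and the lines into dyadic $\delta$-tubes, and choose one $X$ in each square. Dyadic pigeonholing gives a $(\delta,\beta,\delta^{-C\eps'})$-set of squares and numbers $M,a$ with $Ma\ge\delta^{C\eps'}\Lambda$, such that each square is met by $\sim M$ tubes of $\lambda_X$-mass $\sim a$. These tubes form a $(\delta,s,\delta^{-C\eps'})$-set. Since $\lambda_X\le\lambda$, there are $O(1/a)$ tubes in all. By (F), $Ma\lesssim\delta^{\omega-\eps/2}$, which suffices.

For $N>2$, let $\pi$ be a $2\times N$ matrix with independent standard Gaussian entries. Since $\beta<2$ and $s<1$,
$$
\mathbb E\,|\pi X|^{-\beta}\lesssim|X|^{-\beta},\qquad\mathbb E\,|\det(\pi v,\pi v')|^{-s}\lesssim|v\wedge v'|^{-s}.
$$
By Markov's inequality there is $\pi$ with $\|\pi\|\lesssim1$ for which two quantities are at most $\delta^{-C\eps'}$: the $\beta$-energy of $\pi_*\mu$, and the $\mu$-average of the $s$-energies of the projected directions of $\lambda_X/\|\lambda_X\|$. Here all energies are truncated at scale $\delta$. After we discard the points and lines where these energies or the corresponding potentials are large, the projected data satisfy the planar hypotheses with $C\eps'$ in place of $\eps'$.
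\end{proof}

Put $\beta_*=\frac{2+\gamma}{1+\gamma}$ and $\omega(\beta)=\frac12(\beta+\gamma(\beta-1)_+)$, so that $\omega(\beta_*)=1$.

\begin{lemma}\label{filter}
Suppose that $\eta:=\eta_2>0$, and that an extremal $2$-tangent configuration satisfies
\begin{equation}\label{frostman}
\mu(B_{rR}(X))\la r^\beta\|\mu\|\qquad\text{for all $X$ and }R^{-1/2}\le r\le1,
\end{equation}
where $0\le\beta\le\beta_*$. Let $\eps>0$, and let $K=R^{\zeta+o(1)}\le R^{1/2}$ be dyadic with $\zeta>0$. Then there is a filter at scale $\rho=R/K$ with
$$
M:=\sum_T|a_T|^2\chi_T\Omega_T^\rho\la K^{\eps-\omega(\beta)}\qquad\text{and}\qquad\sum_B\int_B|u^B|^2\,d\mu\ga\cB .
$$
\end{lemma}

\begin{proof}
For $\beta=0$ take the trivial filter. Otherwise let $s=\gamma(\beta-1)_++\min\{\eta,\frac12\}\in(0,1)$ and $\Lambda=K^{\eps-\omega(\beta)}$.

\emph{Step 1: Caps.} Let $u_\tau=\sum_{\theta_T\in\tau}a_Tu_T$. We claim that on each level
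\begin{equation}\label{caps}
\sum_\tau\int|u_\tau|^2\,d\mu\la\ell^s\cB .
\end{equation}
For fixed $\tau$, partition $\{|t|\le R\}$ into the sets $\Delta$ on which $x-t\nabla\phi(\xi_\tau)$ lies in a given cube of a grid of side $2\ell R$. Each tube with $\theta_T\in\tau$ meets $\la1$ of them. By \eqref{frostman}, $\mu(\Delta)\la\ell^{(\beta-1)_+}\|\mu\|$.

Apply \eqref{rescale} to $\mu|_\Delta$ and to the tubes of $\tau$ which meet $\Delta$. This maps the frame to the frame at scale $\ell^2R$ and does not increase $\nu$. It multiplies $\dist_T$ by $\ell$, distances by $O(\ell)$, and the angles in \eqref{tangent} by $O(\ell^{-1})$. If $\ell^2R$ is at least a fixed power of $R$, we obtain a $2$-tangent configuration, and \eqref{hyp} applies. If $\ell^2R\la1$, the same bound is trivial, because then there are $\la1$ tubes and $\|\tilde\mu\|\la\nu\la1$. Since $\frac{dq}2(1-\gamma)=d$, in both cases
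$$
\int_\Delta|u_\tau|^2\,d\mu\la(\ell^2R)^\eta\nu^\vt\mu(\Delta)^\gamma\sum_{\theta_T\in\tau,\ T\cap\Delta\neq\emptyset}|a_T|^2 .
$$
Summation gives \eqref{caps}.

\emph{Step 2: Construction.} We imitate the proof of Frostman's lemma. Let $\varphi_\tau\ge0$ have integral one and Fourier support in the polar body of $\{d_\tau\le\ell\rho\}$, and let it decay like $\exp(-(d_\tau/\ell\rho)^{2/3})$. On level $J$ put $\Sigma_\tau=\sum_{\theta_T\in\tau}|a_T|^2\Omega_T^\rho$. Going from small caps to large ones, define
$$
\chi_\tau=\frac{\Lambda\ell_\tau^s}{\Lambda\ell_\tau^s+\Sigma_\tau}*\varphi_\tau,\qquad M_\tau=\chi_\tau\Sigma_\tau,
$$
where for caps of level less than $J$, $\Sigma_\tau$ is the sum of $M_{\tau'}$ over the children of $\tau$. By induction, $\Sigma_\tau$ is $\tau$-slow. So are the fraction and one minus the fraction, and convolution with $\varphi_\tau$ changes both only by bounded factors. Thus $\chi$ is a filter, and
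\begin{equation}\label{balance}
M_\tau\sim\Lambda\ell_\tau^s(1-\chi_\tau).
\end{equation}
On each level we have $M=\sum_\tau M_\tau\prod_{\tau'\supsetneq\tau}\chi_{\tau'}$. Level one gives $M\la\Lambda$.

Put $c_\tau=(1-\chi_\tau)\prod_{\tau'\supsetneq\tau}\chi_{\tau'}\in[0,1]$. By \eqref{balance}, $\sum_\tau c_\tau\sim\ell^{-s}M/\Lambda$ on each level. Telescoping the product $\chi_T$, we get $u-u^B=\sum_\tau c_\tau(c_B)u_\tau$, where the sum extends over all levels. The Cauchy--Schwarz inequality yields
\begin{equation}\label{error}
|u-u^B|^2\la\frac{M(c_B)}\Lambda\sum_\tau\ell_\tau^{-s}|u_\tau|^2 .
\end{equation}

\emph{Step 3: Most cubes have small $M(c_B)$.} Let $\lambda$ give mass $|a_T|^2$ to the axis of $T$. For $X\in B$, let $\lambda_X$ give it mass $|a_T|^2(\chi_T\Omega_T^\rho)(c_B)$. Then $\|\lambda_X\|=M(c_B)$, and up to a negligible part $\lambda_X$ is carried by lines within $O(h^2\rho)$ of $X$. By \eqref{balance}, the directions in a ball of radius $r\ge R^{-1/2}$ have $\lambda_X$-mass $\la\Lambda r^s$.

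Let $Y$ be the union of the cubes with $M(c_B)\ge K^{-\eps_1}\Lambda$. If the constant $\eps_1>0$ is small enough, then $\mu(Y)\le K^{-\eps_1}\|\mu\|$. Otherwise we could dilate by $R^{-1}$ and apply Lemma~\ref{furst} to $\mu|_Y/\mu(Y)$, with $\delta\sim h^2/K$ and $\eps/2$, contradicting the choice of $\Lambda$.

By \eqref{small}, $\int_Y|u|^2d\mu\la K^{-\gamma\eps_1}\cB$. By \eqref{error} and \eqref{caps}, $\sum_{B\not\subset Y}\int_B|u-u^B|^2d\mu\la K^{-\eps_1}\cB$. Since the configuration is extremal, the lemma follows.
\end{proof}

\begin{proposition}\label{planar}
We have $\eta_2=0$.
\end{proposition}

\begin{proof}
Suppose that $\eta=\eta_2>0$, and take an extremal configuration. For $j=J,J-1,\dots,1$ in turn, sort the dyadic cubes of side $H^{-j}R$ by the dyadic size of their mass and keep an extremal piece. By \eqref{small}, only $O(\log R)$ sizes need to be considered each time. Afterwards the occupied cubes of any given side between $R^{1/2}$ and $R$ have equal mass up to factors $R^{o(1)}$. Along a subsequence, the number of occupied cubes of side $R^{1-\zeta}$ is $R^{n(\zeta)+o(1)}$, uniformly in $\zeta\in[0,\frac12]$, with a Lipschitz function $n$. Then \eqref{frostman} holds with
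$$
\beta=\min\Bigl\{\beta_*,\ \inf_{0<\zeta<1/2}\frac{n(\zeta)}\zeta\Bigr\}.
$$
Let $\omega=\omega(\beta)$ and $\eps=\eta/4$.

\textbf{Case 1: $\beta<\beta_*$.} Choose $\zeta\in(0,\frac12)$ with $n(\zeta)\le(\beta+\eps)\zeta$, and take the filter of Lemma~\ref{filter} for $K\sim R^\zeta$. Apply Proposition~\ref{loc} with the occupied cubes as pieces. There are $\la K^{\beta+\eps}$ of them, and $\cE_i\lesssim M(c_{B_i})\la K^{\eps-\omega}$. By Lemma~\ref{classes} and \eqref{bessel},
$$
\sum_{S\in\cS_D}|a_S|^2\la\min\{D,K^{\beta-\omega+2\eps}\}.
$$
Since $1-\gamma-\frac32\vt=\frac{1+\gamma}2$, we obtain
$$
\cB\la\cB\,K^{-\eta+2\eps+e(\beta)},\qquad e(\beta)=\gamma-\tfrac12-\gamma\omega(\beta)+\tfrac{1+\gamma}2(\beta-\omega(\beta)).
$$
The function $e$ is affine on $[0,1]$ and on $[1,\beta_*]$. Its values at $0$, $1$ and $\beta_*$ are $\gamma-\frac12$, $\frac{3\gamma-1}4$ and $0$. So $e(\beta)\le0$, which is a contradiction.

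\textbf{Case 2: $\beta=\beta_*$.} Take the filter of Lemma~\ref{filter} for $K=R^{1/2}$, so that $M\la R^{\eps-1/2}$. On level one we have $\sum_\tau G_\tau=R^{-d/2}M$, and
$$
R^{-d/2}\int M\,d\mu\la\min\bigl\{\nu R^\alpha,\ R^{\eps-\frac{d+1}2}\|\mu\|\bigr\}.
$$
Lemma~\ref{dec}, with $j=1$, $p=6$ and $\mu_\tau=\mu$, gives
$$
\cB\la R^{\frac13}(\nu R^\alpha)^{\frac23-\gamma}\bigl(R^{\eps-\frac{d+1}2}\|\mu\|\bigr)^\gamma=R^{\gamma\eps}\nu^{\frac23-\gamma}\|\mu\|^\gamma .
$$
Here we used that $\frac13+\alpha(\frac23-\gamma)-\frac{(d+1)\gamma}2=\frac{1-\alpha}3-\frac\gamma2=0$ by \eqref{ids}. The right side is $\la R^{\gamma\eps-\eta}\cB$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Propositions~\ref{descent} and~\ref{planar} give $\eta_N=0$. By homogeneity we may assume that $\langle\mu\rangle_q=1$. Expand $f$ in the frame and apply \eqref{hyp} with $m=N$, recalling that $\nu\la1$.
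\end{proof}

\section{The global estimate and its sharpness}\label{s5}

We now remove the loss $R^\eps$ for $q>q_N$. The first step is a power gain for separated waves.

\begin{lemma}\label{broad}
Let $q>q_N$. There is $p\in(2,q)$ with the following property. Let $\langle\mu\rangle_q\le1$, and let $f_1,f_2$ be supported in subsets of $[-\frac12,\frac12]^d$ at distance $\gtrsim1$ from each other, with $\|f_i\|_2\le1$. Then
$$
\mu\bigl(\{\min(|Ef_1|,|Ef_2|)>\lambda\}\bigr)\lesssim\lambda^{-p}\qquad\text{for all }\lambda>0 .
$$
\end{lemma}

\begin{proof}
Restrict $\mu$ to a bounded part of this set, and write $\cM=\|\mu\|=r_0^{dq/2}$. Since $|Ef_i|\lesssim1$, we may assume that $\lambda\lesssim1$ and $\cM\ge1$. It suffices to show that $\lambda^2\cM\lesssim\cM^{1-2/q-c}$ for some $c>0$. As $q>\frac{2N}{N-1}$, we can fix $\kappa>0$ with $1+2\kappa<\frac{d(q-2)}2$.

Successively remove boxes of radius at most $r_0^{1+\kappa}$ whose remaining mass exceeds $r_0^{-\kappa}\cM$. This stops after at most $r_0^\kappa$ steps and leaves a measure $\mu_0$. A box of radius $r$ has $\mu_0$-mass at most $\min\{r^{dq/2},r_0^{-\kappa}\cM\}$ if $r\le r_0^{1+\kappa}$, and at most $\cM$ otherwise. Hence $\langle\mu_0\rangle_{q_N}\le\cM^{1-q_N/q-c'}$ for some $c'>0$.

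Insert into $E$ a smooth cutoff which is supported in $[-1,1]^d$ and equals one on $[-\frac12,\frac12]^d$. The kernel of $EE^*$ is then $O(|X|^{-d/2})$. Partition $\R^N$ into cubes of side $\cM^{2/d}$. Nonadjacent pairs of cubes contribute $O(1)$ to the norm of $EE^*$ on $L^2(\mu_0)$. The other pairs are controlled by Theorem~\ref{local} and the Cauchy--Schwarz inequality. For small $\eps$ this gives
$$
\lambda^2\|\mu_0\|\lesssim1+\cM^\eps\langle\mu_0\rangle_{q_N}^{2/q_N}\cM^{1-2/q_N}\lesssim\cM^{1-2/q-c}.
$$

Now consider a removed box with radius $r$ and slope $v$. On the support of one of the $f_i$ we have $|\nabla\phi-v|\gtrsim1$. Split this function into $O(1)$ pieces $g$ supported in small cubes, on each of which $n\cdot(\nabla\phi-v)\gtrsim1$ for a unit vector $n$. By Plancherel's theorem, $Eg$ is bounded in $L^2$ of every hyperplane $\{n\cdot(x-tv)=\mathrm{const}\}$. The function $|Eg|^2$ is bounded by its weighted unit scale averages, and unit balls have mass $O(1)$. So $\lambda^2$ times the mass of the box is $O(r)$. All removed boxes together contribute $O(r_0^{1+2\kappa})$ to $\lambda^2\cM$. This is acceptable, since $\cM^{1-2/q}=r_0^{d(q-2)/2}$.
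\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Given an $r$-tube $T$, a modulated indicator function $F$ of a suitable cap of radius $c/r$ satisfies $|\check F_\sigma|\gtrsim r^{-d/2}\|F\|_2$ on $T$. So the constant in \eqref{ext} is $\gtrsim[\mu]_q$.

For the converse, divide the sphere into small caps, rotate and rescale. It then suffices to prove $\|Ef\|_{L^q(\mu)}\lesssim\|f\|_2$ when $\langle\mu\rangle_q\le1$ and $\supp f\subset[-\frac12,\frac12]^d$. We use a broad--narrow decomposition as in \cite{BG}. For $j\ge2$ let
$$
b_j=\max_{\tau,\tau'}\min\bigl(|E(f\one_\tau)|,|E(f\one_{\tau'})|\bigr),
$$
where $\tau,\tau'$ are nonadjacent dyadic cubes of side $2^{-j}$ at distance $O(2^{-j})$. Then
\begin{equation}\label{pointwise}
|Ef|\lesssim\sum_jb_j .
\end{equation}
Indeed, fix $X$ and start with the $2^d$ dyadic cubes of side $\frac12$ which make up $[-\frac12,\frac12]^d$. At step $j$, subdivide the current cubes, choose the subcube $\tau$ maximizing $|E(f\one_\tau)(X)|$, and keep only $\tau$ and the subcubes adjacent to it. The discarded cubes contribute $O(b_j(X))$, and the contribution of the retained ones tends to zero.

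Let $p$ be as in Lemma~\ref{broad}. Choose $r\in(2,p)$ so close to $2$ that $p/r'<q/2$, and let $\|f\|_r=1$. By \eqref{rescale}, Lemma~\ref{broad} and H\"older's inequality, summed over the pairs $\tau,\tau'$,
$$
\mu(\{b_j>\lambda\})\lesssim2^{jd(q/2-p/r')}\lambda^{-p},\qquad b_j\lesssim2^{-jd/r'}.
$$
Given $\lambda\lesssim1$, choose $j_0$ such that $2^{-j_0d/r'}$ is a small constant multiple of $\lambda$. If $|Ef(X)|>\lambda$, then by \eqref{pointwise} there is $j\le j_0$ with $b_j(X)\gtrsim\lambda(1+j_0-j)^{-2}$. Summing over these $j$, we get
$$
\mu(\{|Ef|>\lambda\})\lesssim2^{j_0dq/2}\sim\lambda^{-qr'/2}.
$$
Thus $E$ is of weak type $(r,qr'/2)$. It is also of type $(1,\infty)$. Since $q\ge2$, the Marcinkiewicz theorem gives the strong type $(2,q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $a=\frac{d(q-2)}4\in[0,1)$, so that $\frac{dq}2=d+2a$. Let $M$ be a large integer and $R=M^{3/(1-a)}$. Write $x=(x_1,x'')$ and $\xi=(\xi_1,\xi'')$. With a small constant $c>0$, put
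\begin{align*}
\Gamma&=\{|\xi_1|\le1,\ \dist(\xi_1,M^{-1}\Z)\le R^{-1},\ |\xi''|\le R^{-1/2}\},\\
Y&=\{|x_1|,|t|\le cR,\ |x''|\le cR^{1/2},\ \dist(x_1,2\pi M\Z)\le c,\ \dist(t,4\pi M^2\Z)\le c\}.
\end{align*}
On $Y\times\Gamma$ we have $x\cdot\xi-t|\xi|^2/2\in2\pi\Z+O(c)$. Moreover $|\Gamma|\sim MR^{-(d+1)/2}$ and $|Y|\sim M^{-3}R^{(d+3)/2}$. Therefore
\begin{equation}\label{gain}
|Y|\,|\Gamma|^{q/2}\sim R^{\frac{d(1-a)-a(1+2a)}{3d}},
\end{equation}
and the exponent is positive precisely because $q<q_N$.

Let $r\ge1$. Consider a set which lies in a time interval of length $O(r^2)$ and whose time slices have diameter $O(r)$. It meets $Y$ in measure
\begin{equation}\label{count}
\lesssim\Bigl(1+\frac{\min(r^2,R)}{M^2}\Bigr)\Bigl(1+\frac rM\Bigr)\min(r,R^{1/2})^{d-1}\lesssim r^{d+2a},
\end{equation}
as one checks separately for $r\le M$, $M\le r\le R^{1/2}$ and $r\ge R^{1/2}$.

For $\eps\le R^{-1}$ let $Q_M(x,t)=\eps^{2-2a}\one_Y(\eps x,\eps^2t)$. We claim that $[Q_M]_q\lesssim1$. For $r$-tubes with $r\ge\eps^{-1}$ whose axis makes an angle at most $\pi/4$ with the $t$-axis, use \eqref{count} with $\eps r$ in place of $r$. In any other $r$-tube, each line parallel to the axis meets $\supp Q_M$ in length $\lesssim\min(r^2,\eps^{-2})$. Its mass is therefore $\lesssim\eps^{2-2a}r^d\min(r^2,\eps^{-2})\le r^{d+2a}$.

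Define $F$ on the upper hemisphere, parametrized by $\xi$, by $F\,d\sigma=\one_\Gamma(\xi/\eps)\,d\xi$. Then $\|F\|_2^2\sim\eps^d|\Gamma|$. Since $\eps^{-2}(1-\sqrt{1-\eps^2|\xi|^2})\to|\xi|^2/2$, we have $|\check F_\sigma|\gtrsim\eps^d|\Gamma|$ on $\supp Q_M$ once $\eps=\eps(M)$ is small. So the constant in \eqref{ext} for $Q_M$ is $\gtrsim|Y||\Gamma|^{q/2}$. By \eqref{gain} we can choose $M_j$ for which it exceeds $4^j$. The weight $Q=\sum_j2^{-j}Q_{M_j}$ has the required properties.
\end{proof}

\section{Resolvent estimates and dual bound states}\label{s6}

Write $\Phi=\Phi_1+\Phi_2$, where $\widehat{\Phi_1}$ is the product of $\widehat\Phi=(2\pi)^{-N/2}(|\xi|^2-1-i0)^{-1}$ with a smooth cutoff equal to one near $\Sp$. Then $\Phi_1$ is bounded, and $|\Phi_2(X)|\lesssim_k|X|^{2-N}(1+|X|)^{-k}$ for all $k$. Hence convolution with $\Phi_2$ maps $L^{p'}$ to $L^p$ for $2\le p\le\frac{2N}{N-2}$.

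\begin{lemma}\label{twoweight}
For $p,r\in(q_N,\infty)$ and weights $Q_1,Q_2\ge0$,
$$
\bigl\|Q_2^{1/r}\,\Phi_1*(Q_1^{1/p}v)\bigr\|_r\lesssim[Q_1]_p^{1/p}[Q_2]_r^{1/r}\|v\|_{p'} .
$$
\end{lemma}

\begin{proof}
Up to rotations, $\widehat{\Phi_1}$ is a finite sum of terms
$$
\psi_1(\xi,\xi_N)\,\frac{\psi_0(\xi)^2}{\xi_N-\sqrt{1-|\xi|^2}-i0},\qquad\psi_1\in C_c^\infty(\R^N),\quad\psi_0\in C_c^\infty(\{|\xi|<\tfrac12\}).
$$
The factor $\psi_1$ is an average of translations with an integrable weight. Since $[\,\cdot\,]_p$ is translation invariant, we may omit it. Let $U(t)$ be the Fourier multiplier $\psi_0(\xi)e^{it\sqrt{1-|\xi|^2}}$ on $\R^d$, with $\psi_0$ real. The remaining operator is a multiple of
$$
g\mapsto\int_{t'<t}U(t)U(t')^*g(\cdot,t')\,dt' .
$$
Without the restriction $t'<t$, the estimate follows from Theorem~\ref{main}(i) and its dual. As $p'<2<r$, the Christ--Kiselev lemma \cite{CK} allows us to impose this restriction.
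\end{proof}

\begin{proof}[Proof of Theorem~\ref{resolvent}]
Sufficiency follows from Lemma~\ref{twoweight} and the bound for $\Phi_2$. Conversely, for bounded $v$ with compact support and $g=Q^{1/p}v$,
$$
\operatorname{Im}\int\bar g\,\cR g\,dx=\frac\pi2\int_{\Sp}|\hat g|^2\,d\sigma .
$$
So the resolvent estimate implies the dual form of \eqref{ext} with $q=p$ and $\mu=Q\,dx$. Hence $[Q]_p<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nlh}]
The hypothesis implies that $[Q]_p<\infty$ and that $\int_{B_1(x)}Q\to0$ as $|x|\to\infty$. We claim that $\mathcal Kv=Q^{1/p}(\re\Phi)*(Q^{1/p}v)$ defines a compact operator from $L^{p'}$ to $L^p$. By Lemma~\ref{twoweight}, the part involving $\Phi_1$ is a norm limit of operators with bounded, compactly supported kernels. Since $p<\frac{2N}{N-2}$, we have $\Phi_2\in L^{p/2}$, so by Young's inequality we may replace $\Phi_2$ by some $\varphi\in C_c^\infty$. For such $\varphi$,
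$$
\int_{|x|>n}Q|\varphi*g|^p\,dx\lesssim\|g\|_{p'}^p\sup_{|x|>n-1}\int_{B_1(x)}Q .
$$
So this part is also such a norm limit, and the claim follows.

Because $\re\Phi>0$ near the origin, $\int v\,\mathcal Kv\,dx>0$ when $v$ is the indicator function of a small ball on which $Q\not\equiv0$. By compactness, this quadratic form attains a positive maximum on the unit ball of real $L^{p'}$. A multiple $v$ of a maximizer satisfies $\mathcal Kv=|v|^{p'-2}v$. Put $u=(\re\Phi)*(Q^{1/p}v)$. Then $Q^{1/p}u=|v|^{p'-2}v$, and hence $Q^{1/p}v=Q|u|^{p-2}u$. So $u$ is a nontrivial solution of the integral equation and of the differential equation, and $\int Q|u|^p\,dx<\infty$.

Finally, let $\frac{2(N+1)}{N-1}\le r<\infty$, so that $[1]_r<\infty$. By Lemma~\ref{twoweight} and its compact Fourier support, $\Phi_1*(Q^{1/p}v)$ lies in $W^{2,r}\cap L^\infty$. Thus $u\in L^\infty+L^p$, and the subcritical elliptic bootstrap on unit balls gives $u\in L^\infty$. It follows that $Q|u|^{p-2}u\in L^{p'}\cap L^\infty$. Its convolution with $\Phi_2$ therefore lies in $W^{2,r}$ as well.
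\end{proof}

\end{document}
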